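\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\begin{document}

\title{Algebraic independence for Newton's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a polynomial of degree $d\geq 3$ in $n\geq 2$ variables with algebraically independent coefficients. We prove that every nonconstant solution of Newton's equation $\ddot q=-\nabla V(q)$ is Zariski dense in its energy level. More generally, any $m$ distinct nonconstant solutions and their velocities generate a field of transcendence degree $m(2n-1)$. Thus, conservation of energy is the only algebraic relation among them. We also show that the Schr\"odinger operator of $V$ generates a maximal left ideal of the Weyl algebra.
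\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A particle in a potential $V$ moves according to Newton's equations
\begin{equation}\label{eq:newton}
\dot q=p,\qquad \dot p=-\nabla V(q),
\end{equation}
and it stays on a level set $E_h=\{H_V=h\}$ of the energy $H_V=\frac12\,p\cdot p+V(q)$. Since the work of Poincar\'e~\cite{Poi92} and Fermi~\cite{Fer23}, one asks whether a general mechanical system obeys any further constraint. From the viewpoint of measure theory it does: generic Hamiltonian systems have invariant tori and are not ergodic~\cite{MM74}. When $V$ is a polynomial, one can ask instead for algebraic constraints. Here, most results concern first integrals and invariant hypersurfaces. Yoshida~\cite{Yos87} and Morales-Ruiz and Ramis~\cite{MR01} found strong obstructions to the integrability of homogeneous potentials (see also~\cite{Prz07}), and Maciejewski and Przybylska~\cite{MP04} related invariant hypersurfaces to first integrals. These results do not exclude invariant subvarieties of higher codimension, such as an algebraic torus or a single algebraic orbit at an exceptional energy.

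Much more is known for vector fields with no mechanical structure. By theorems of Jouanolou~\cite{Jou79} and of Coutinho and Pereira~\cite{CP06}, a very general foliation by curves of large enough degree has no proper invariant subvariety of positive dimension. Jaoui~\cite{Jao23} and DeVilbiss and Freitag~\cite{DF23} proved the strong minimality of large classes of generic differential equations, as predicted by Poizat. It is conjectured in~\cite{DF23} that any two solutions of a generic equation are algebraically independent. Newton's equations are not generic in this sense. For instance, the criterion of~\cite{Jao23} requires a non-resonant equilibrium, while the eigenvalues of a Hamiltonian equilibrium come in opposite pairs. This leaves the following question.

\begin{question}\label{q:main}
For a very general polynomial potential of given degree, is conservation of energy the only algebraic relation satisfied by the nonconstant solutions of~\eqref{eq:newton}?
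\end{question}

The answer is negative for quadratic potentials. To our knowledge, it was not known for any degree $d\geq 3$ in any dimension $n\geq 2$. In this article, we give a positive answer in all of these cases. We call a polynomial, or a form, \emph{generic} if its coefficients are algebraically independent over $\QQ$. Very general complex polynomials and almost all real polynomials are generic. We begin with a single solution.

\begin{theorem}\label{thm:dense}
Let $V$ be a generic polynomial of degree $d\geq 3$ in $n\geq 2$ variables. The irreducible subvarieties of $\CC^{2n}$ invariant under~\eqref{eq:newton} are the equilibria, the energy levels, and $\CC^{2n}$. In particular, every nonconstant solution is Zariski dense in its energy level.
\end{theorem}

No solution and no energy is excluded. For example, a nonconstant polynomial in $q$, such as the moment of inertia, is constant only along the equilibria. Statements of this type were proved by Schmah and Stoica~\cite{SS07} for a fixed function and generic smooth potentials, in connection with Saari's conjecture. Our main result treats any number of solutions over any differential field.

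\begin{theorem}\label{thm:indep}
Let $V$ be a generic polynomial of degree $d\geq 3$ in $n\geq 2$ variables. Let $K\subseteq L$ be differential fields whose constants contain $\CC$. Let $\gamma_1,\dots,\gamma_m\in L^{2n}$ be distinct solutions of~\eqref{eq:newton} with energies in $\CC$, none of which is algebraic over $K$. Then
\[
\trdeg_K K(\gamma_1,\dots,\gamma_m)=m(2n-1).
\]
\end{theorem}

By Theorem~\ref{thm:dense}, this applies to $K=\CC(t)$ and any distinct nonconstant analytic solutions on a common interval. In the language of model theory, the energy levels are strongly minimal, pairwise orthogonal, and completely disintegrated. Analogous theorems for Painlev\'e equations are due to Nishioka~\cite{Nis04} and to Nagloo and Pillay~\cite{NP14}. Our proof uses no model theory.

Part of the argument only involves the leading form of $V$. It gives the next two statements, in which the terms of lower degree are arbitrary.

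\begin{theorem}\label{thm:leading}
Let $V$ be a polynomial of degree $d\geq 3$ in $n\geq 2$ variables with generic leading form. For every $h\in\CC$, the proper irreducible invariant subvarieties of $E_h$ are the equilibria on it and at most finitely many curves. If $V$ is homogeneous, then these curves are motions along lines through the origin.
\end{theorem}

\begin{theorem}\label{thm:weyl}
Let $V$ be as in Theorem~\ref{thm:leading}. Then $\mathcal{H}=-\frac12\Delta+V$ generates a maximal left ideal of the Weyl algebra $A_n$.
\end{theorem}

Hence, a linear differential operator with polynomial coefficients that kills one nonzero solution of $\mathcal{H}\psi=\lambda\psi$ is a left multiple of $\mathcal{H}-\lambda$. Principal maximal ideals of $A_n$ were discovered by Stafford~\cite{Sta85}. Bernstein and Lunts~\cite{BL88,Lun89} obtained them from operators with generic symbol.

We outline the proofs. An invariant subvariety of $E_h$, even one defined over a differential field, has a cone at infinity that is invariant under the leading part of~\eqref{eq:newton}. Weight arguments of this kind go back to the work on the first Painlev\'e equation~\cite{Nis88,Ume90}. As in~\cite{BL88,CP06}, we study this cone at a singular point of the foliation at infinity. If it exists for the generic potential, then it exists for all potentials in a dense open set. Such a set meets infinitely many hypersurfaces along which the eigenvalues at the singular point are resonant. We show that the resonant terms of the normal form do not vanish there, and that they force the cone to be a curve or to be as large as possible.

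Curves need a separate argument, since the energy may depend on the potential. We deform a potential that has an invariant line. An invariant curve would then give an algebraic normal vector field along the line, and we rule this out by bounding its poles. Finally, a relation between several solutions defines an unramified cover of a product of energy levels. This reduces Theorem~\ref{thm:indep} to the absence of affine symmetries of $V$.

\section{Preliminaries}\label{sec:prelim}

In this section, we fix notation and compute Newton's equations near a singular point at infinity.

\begin{notation}
We fix $n\geq 2$ and $d\geq 3$, and we set $r=n-1$ and $\kappa=1+d/2$. The coordinates are $q=(q_0,\dots,q_r)$ and $p=(p_0,\dots,p_r)$, and a dot denotes the standard bilinear form. We write $V$ for a polynomial of degree $d$, $U$ for its leading form, and
\[
X_V=\sum_i \big(p_i\,\partial_{q_i}-(\partial_iV)\,\partial_{p_i}\big),\qquad E_\infty=\{H_U=0\}.
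\]
The polynomials $H_V-h$ and $H_U$ are irreducible, being quadratic in $p_0$ with non-square discriminant. We give weight $2$ to each $q_i$ and weight $d$ to each $p_i$. A \emph{cone} is a closed set stable under the corresponding action of the multiplicative group. The derivation $X_U$ raises weights by $d-2>0$, and $X_V-X_U$ raises them by less.

All differential fields contain $\CC$, and their derivation $D$ vanishes on $\CC$. A \emph{solution} in such a field is a point $\gamma=(q,p)$ with $Dq=p$, $Dp=-\nabla V(q)$, and $H_V(\gamma)\in\CC$. A point of an affine space is \emph{generic} if its coordinates are algebraically independent over $\QQ$. A constructible set that is stable under $\operatorname{Aut}(\CC)$ and is not Zariski dense contains no generic point.
\end{notation}

A subvariety is \emph{invariant} under a derivation if its ideal is stable. We use two facts about a derivation of a finitely generated algebra over a field of characteristic zero~\cite{Sei66,Sei67}. First, the minimal primes of a stable ideal are stable. Second, if the algebra is a domain, then the derivation preserves its normalization.

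\begin{lemma}\label{lem:infinity}
Let $K$ be an algebraically closed differential field, and let $\gamma$ be a solution in an extension of $K$. Then $E_\infty$ contains an irreducible $X_U$-invariant cone over $K$ of dimension $\trdeg_KK(\gamma)$.
\end{lemma}

\begin{proof}
Let $I\subset K[q,p]$ be the ideal of $\gamma$, and let $I_\infty$ be spanned by the parts of top weight $f_\infty$ of the elements $f\in I$. The two ideals have the same dimension, and $H_U\in I_\infty$. For $f\in I$, we have $f^D+X_Vf\in I$, where $f^D$ is obtained by differentiating the coefficients. As $d>2$, the polynomial $X_Uf_\infty$ is either zero or the part of top weight of $f^D+X_Vf$. So $I_\infty$ is stable under $X_U$, and we take a component of maximal dimension of its zero set.
\end{proof}

\begin{definition}
A \emph{Darboux point} of $U$ is a point $[c]\in\PP^{r}$ such that $\nabla U(c)\in\CC c$. It is \emph{isotropic} if $c\cdot c=0$.

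Let $B$ be the affine space of pairs $b=(\alpha,\Psi)$, where $\alpha\in\CC^r$ and $\Psi$ is a polynomial in $x_1,\dots,x_r$ whose terms have degree between $3$ and $d$. For $b\in B$, we set $\beta_i=-\kappa-\alpha_i$ and
\[
\Phi(x)=-\tfrac12\sum_i\alpha_i\beta_ix_i^2+\Psi(x).
\]
The \emph{normalized form} $U_b$ is the form of degree $d$ given by
\[
-2\,U_b(1,x)=1+\tfrac d2\,x\cdot x+2\Phi(x).
\]
\end{definition}

A \emph{similarity} is a matrix $g$ with $g^Tg=\lambda\,\mathrm{Id}$ and $\lambda\neq 0$. The map $(q,p)\mapsto(gq,gp)$ takes Newton's equations for $V$ to those for $g\cdot V=\lambda\,V\circ g^{-1}$.

\begin{lemma}\label{lem:generic}
Let $U$ be a generic form. Then the following statements hold.
\begin{enumerate}
\item The gradient $\nabla U$ vanishes only at the origin. There are finitely many Darboux points, and none of them is isotropic.
\item An invertible matrix that preserves both $U$ and $q\cdot q$ up to scalars is a scalar.
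\item Every Darboux point is moved to $[1:0:\dots:0]$ by a similarity $g$ such that $g\cdot U=U_b$ for a generic $b\in B$. The entries of $g$ and $b$ are algebraic over the field $\QQ(U)$ generated by the coefficients of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the dimension of the space of forms. The pairs consisting of a form and one of its Darboux points $[c]$ form a vector bundle over $\PP^r$ of total dimension $N$. On a dense open subset of it, we have $c\cdot c\neq 0$ and $U(c)\neq 0$, and the Hessian at $c$ has distinct eigenvalues on $c^\perp$. The complement has dimension less than $N$, so these conditions hold at all Darboux points of a generic form. Since $\{U=0\}\subset\PP^r$ is smooth, we obtain (1).

A smooth hypersurface of degree at least $3$ has finitely many projective automorphisms, and a nontrivial one does not preserve a general quadric. All smooth quadrics are projectively equivalent, so (2) follows.

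For (3), we rotate $[c]$ to $[1:0:\dots:0]$, diagonalize the Hessian on $c^\perp$ by an orthogonal matrix, and rescale. This gives $g\cdot U=U_b$. The group of similarities has dimension $1+r(r+1)/2=N-\dim B$, and $\QQ(U)\subseteq\QQ(g,b)$. Comparing transcendence degrees gives the remaining assertions.
\end{proof}

\begin{construction}\label{con:chart}
Suppose that $U=U_b$. After subtracting $h$ from $V$, we may work at energy zero. Where $q_0p_0\neq 0$, we set
\[
u=1/q_0,\qquad x_i=q_i/q_0,\qquad v_i=p_i/p_0,\qquad y_i=v_i-x_i\qquad(1\leq i\leq r).
\]
The polynomial $W(u,x)=-2u^dV(1/u,x/u)$ satisfies $W(0,x)=-2U_b(1,x)$, and the energy level is given by
\begin{equation}\label{eq:level}
p_0^2\,(1+v\cdot v)=q_0^d\,W.
\end{equation}
Let a prime denote the derivation $(q_0/p_0)X_V$. Where $W\neq 0$, we get
\begin{equation}\label{eq:slope}
v_i'=(1+v\cdot v)\,\frac{q_0(\partial_iV-v_i\,\partial_0V)}{2V}.
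\end{equation}
Hence $u'=-u$, and
\begin{equation}\label{eq:reduced}
x'=y,\qquad y'=-y+\frac{1+v\cdot v}{2W}\Big(\nabla_xW-v\,(d-x\cdot\nabla_x-u\partial_u)W\Big).
\end{equation}
We abbreviate~\eqref{eq:reduced} as $z'=\Xi(u,z)$, where $z=(x,y)$. The rational map $\Xi$ is regular at the origin and vanishes there. We write $\xi_b=\Xi(0,\cdot)$. This is the vector field on $\CC^{2r}$ obtained from $V=U_b$.

The linear part $\Lambda$ of $\xi_b$ is $x_i'=y_i$, $y_i'=-\kappa y_i-\alpha_i\beta_ix_i$. Its eigenvalues are $\theta_i=\alpha_i$ and $\theta_{r+i}=\beta_i$. Let $a\mapsto a^*$ be the involution of $\{1,\dots,2r\}$ exchanging $i$ and $r+i$, so that $\theta_a+\theta_{a^*}=-\kappa$. If $\alpha_i\neq\beta_i$ for all $i$, then $\Lambda$ is diagonal in the coordinates $z_1,\dots,z_{2r}$ defined by
\[
x_i=z_i+z_{i^*},\qquad y_i=\alpha_iz_i+\beta_iz_{i^*}.
\]
We denote the corresponding basis by $e_1,\dots,e_{2r}$.
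\end{construction}

\section{Invariant cones}\label{sec:cones}

In this section, we prove the following theorem and deduce Theorem~\ref{thm:weyl} from it. The local analysis at a Darboux point is in Subsection~\ref{subsec:res}. In Subsection~\ref{subsec:global}, we show that every invariant cone passes through such a point.

\begin{theorem}\label{thm:cones}
Let $U$ be a generic form, and let $K\supseteq\CC$ be an algebraically closed field. An irreducible $X_U$-invariant cone $Y\subseteq E_\infty$ over $K$ of dimension at least $2$ equals $E_\infty$.
\end{theorem}

\subsection{Resonances at a Darboux point}\label{subsec:res}

A monomial vector field $z^\mu\partial_{z_c}$ of degree at least $2$ is \emph{resonant} if $\sum_a\mu_a\theta_a=\theta_c$, that is, if it commutes with $\Lambda$. By the Poincar\'e--Dulac theorem (see~\cite[\S4]{IY08}), a formal change of coordinates tangent to the identity brings $\xi_b$ to the form $\Lambda+N$, where $N$ is a sum of resonant terms.

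\begin{lemma}\label{lem:resonance}
Let $a\neq c$ be indices and let $k\geq 2$. For all $b$ in a Zariski dense subset of the hyperplane $\{\theta_c=k\theta_a\}\subset B$, we have $\alpha_i\neq\beta_i$ for all $i$, and the normal form of $\xi_b$ is $\Lambda+N$ with
\[
N=\begin{cases}
A\,z_a^k\,\partial_{z_c}&\text{if }c=a^*,\\
A\,z_a^k\,\partial_{z_c}+A'\,z_a^{k-1}z_{c^*}\,\partial_{z_{a^*}}&\text{if }c\neq a^*,
\end{cases}
\qquad A\neq 0.
\]
\end{lemma}

\begin{proof}
We first fix the eigenvalues. Call a pair $\{j,j^*\}$ \emph{passive} if it contains neither $a$ nor $c$. If $c=a^*$, then $\theta_a=-\kappa/(k+1)$, and we take the $\alpha_j$ of the passive pairs to be algebraically independent. If $c\neq a^*$, we take these numbers together with $\theta_a$ to be algebraically independent. Such choices are Zariski dense.

We check that only the displayed terms are resonant. Give $z_j$ the weight $\theta_j$. Suppose that $c=a^*$. The variables $z_a$ and $z_{a^*}$ and the passive products $z_jz_{j^*}$ have the negative weights $-\kappa/(k+1)$, $-k\kappa/(k+1)$, and $-\kappa$. A monomial with the weight of a passive variable is that variable times a product of these, so it is linear. A monomial of weight $\theta_a$ or $\theta_{a^*}$ is itself a product of these, and the only nonlinear one is $z_a^k$.

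Suppose that $c\neq a^*$. Mark $z_{a^*}$, $z_{c^*}$, and one variable of each passive pair. The weight of a monomial is an integral combination of $\theta_a$ and the unmarked passive eigenvalues, minus $\kappa$ times the number of marked factors. So a monomial with the weight of an unmarked variable has no marked factor, and the only nonlinear one is $z_a^k$. A monomial with the weight of a marked variable has exactly one marked factor, and the only nonlinear one is $z_a^{k-1}z_{c^*}$.

It remains to show that $A\neq 0$ for general $\Psi$. If $A=0$, then the $z_a$-axis of the normal form gives a formal curve $z(w)=we_a+O(w^2)$ with
\begin{equation}\label{eq:separatrix}
\theta_aw\,\frac{dz}{dw}\equiv\xi_b(z(w))\pmod{w^{k+1}}.
\end{equation}
This congruence determines the coefficients of $w^2,\dots,w^{k-1}$. Its solvability in degree $k$ is a polynomial condition on the nonlinear Taylor coefficients of the vector field, and hence on $\Psi$. So it suffices to find one $\Psi$ for which~\eqref{eq:separatrix} has no solution.

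Take a cubic form $\Psi$, replace it by $\Psi/\varepsilon$, and substitute $(\varepsilon x,\varepsilon y)$ for $(x,y)$ in~\eqref{eq:reduced}. The substitution does not affect solvability. As $\varepsilon\to 0$, the Taylor coefficients of the resulting field tend to those of the damped oscillator
\begin{equation}\label{eq:damped}
x_i''+\kappa x_i'+\alpha_i\beta_ix_i=\partial_{x_i}\Psi\qquad(1\leq i\leq r).
\end{equation}
Thus, it is enough to show that~\eqref{eq:separatrix} has no solution for this system. The prime now stands for $\theta_aw\,d/dw$. Let $a\in\{i,i^*\}$ with $i\leq r$, and write $x_i=\sum_{j\geq 1}f_jw^j$, where $f_1=1$. For $\Psi=x_i^3/3$, the $i$-th equation reads
\begin{equation}\label{eq:recursion}
(j-1)\,\theta_a\,(j\theta_a-\theta_{a^*})\,f_j=\sum_{0<m<j}f_mf_{j-m}.
\end{equation}

If $c=a^*$, the factor on the left is $\theta_a^2(j-1)(j-k)$. It is negative for $1<j<k$, so $(-1)^{j-1}f_j>0$ for $j<k$. For $j=k$, the left side vanishes, while all terms on the right have the same sign. So there is no solution.

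If $c\neq a^*$, let $c\in\{l,l^*\}$ with $l\leq r$, and take $\Psi=x_i^3/3+\tau x_i^2x_l$. The coefficient of $w^k$ in the $l$-th equation gives
\[
0=\tau\sum_{0<m<k}f_mf_{k-m}.
\]
The $f_m$ with $m<k$ are polynomials in $\tau$, and they satisfy~\eqref{eq:recursion} at $\tau=0$. There, the factor on the left is $(j-1)\theta_a((j+1)\theta_a+\kappa)$. So at $\tau=0$ the sum is a rational function of $\theta_a$ over $\QQ$ that is positive for $\theta_a>0$. It does not vanish at our transcendental $\theta_a$. Therefore, there is no solution for small $\tau\neq 0$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $b\in B$ be generic. An irreducible $\xi_b$-invariant subvariety $S\subseteq\CC^{2r}$ through the origin is $\{0\}$ or $\CC^{2r}$.
\end{proposition}

\begin{proof}
For $a\neq c$, consider the following property of a subset $T\subseteq\CC^{2r}$:
\begin{itemize}
\item[$(P_{a,c})$] If $z\in T$, $z_a\neq 0$, and either $c=a^*$ or $z_{c^*}=0$, then $z+\CC e_c\subseteq T$.
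\end{itemize}

First, let $b$ be one of the resonant parameters of Lemma~\ref{lem:resonance}. Let $S$ be a $\xi_b$-invariant subvariety through the origin, $I\subset\CC[[z]]$ its ideal, and $T$ its tangent cone. The normalizing change of coordinates does not alter $T$. Let $\mathfrak m$ be the maximal ideal. On $\CC[[z]]/\mathfrak m^j$, the operators $\Lambda$ and $N$ are the semisimple and nilpotent parts of $\Lambda+N$. So $N$ preserves $I+\mathfrak m^j$ for all $j$, and therefore it preserves $I$. As $N$ is homogeneous, it also preserves the ideal of lowest forms of $I$. Hence, $T$ is stable under the flow of $N$. The orbit of a point $z$ as in $(P_{a,c})$ is the line $z+\CC e_c$, so $T$ satisfies $(P_{a,c})$.

Now fix $e\geq 1$. Consider the parameters $b$, with $\alpha_i\neq\beta_i$ for all $i$, for which some irreducible invariant subvariety through the origin of degree at most $e$ has a tangent cone that fails $(P_{a,c})$. Subvarieties of bounded degree and their tangent cones form finitely many algebraic families, so this set is constructible. It is stable under $\operatorname{Aut}(\CC)$. By the previous paragraph, it misses a dense subset of $\{\theta_c=k\theta_a\}$ for every $k\geq 2$. These hyperplanes are distinct, so the set is not dense and contains no generic point.

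Thus, for generic $b$, the tangent cone $T$ of $S$ satisfies every $(P_{a,c})$. Suppose that $T\neq\{0\}$. Using the properties with $c\neq a^*$, we find a point of $T$ at which every pair $(z_j,z_{j^*})$ is nonzero. By $(P_{j,j^*})$ and $(P_{j^*,j})$, a nonzero pair can be replaced by any other nonzero pair without leaving $T$. So $T=\CC^{2r}$. We conclude because $\dim S=\dim T$.
\end{proof}

\subsection{Cones in the zero energy level}\label{subsec:global}

The next lemma is a weighted version of a fact used in~\cite{BL88,CP06}. We prove it by the method of Bott~\cite{Bot67}.

\begin{lemma}\label{lem:fixed}
Let $R=\sum_i(2q_i\partial_{q_i}+d\,p_i\partial_{p_i})$. Every irreducible $X_U$-invariant cone $Y\subseteq\CC^{2n}$ of dimension $m+1\geq 2$ contains a nonzero point at which $X_U$ is a multiple of $R$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the open set where $R$ and $X_U$ are linearly independent, and suppose that $Y\setminus\{0\}\subset\Omega$. Set $\rho=\sum_i(|q_i|^{2d}+|p_i|^4)$. The Hermitian metric $\rho^{-1/d}\sum|dq_i|^2+\rho^{-1/2}\sum|dp_i|^2$ is $\CC^*$-invariant. Let $\eta$ be the $(1,0)$-form on $\Omega$ with $\eta(R)=1$ that vanishes on $X_U$ and on the orthogonal complement of the span of $R$ and $X_U$. Let $\eta_0=\frac1{2d}\partial\log\rho$. Both forms are smooth and $\CC^*$-invariant, and $\eta_0(R)=1$.

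We pull back by the finite map that squares the first $n$ coordinates and raises the last $n$ to the power $d$. Then $\eta-\eta_0$, $\bar\partial\eta$, and $\bar\partial\eta_0$ descend to smooth forms on an open subset of $\PP^{2n-1}$. This subset contains the projectivization $Y'$ of the preimage of $Y$, which has pure dimension $m$. By Stokes' theorem for analytic sets,
\[
\int_{Y'}(\bar\partial\eta)^m=\int_{Y'}(\bar\partial\eta_0)^m.
\]
The right side is nonzero, since $\bar\partial\eta_0$ is a nonzero multiple of the pullback of the Fubini--Study form by a finite endomorphism. On the other hand, $R$ and $X_U$ are holomorphic and $\eta$ is constant on them, so their contractions with $\bar\partial\eta$ vanish. They are independent and tangent to $Y$. Hence $\bar\partial\eta$ has rank at most $m-1$ on $Y$, and the left side is zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}]
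The pair $(U,Y)$ is defined over a countable algebraically closed field. Embedding it in $\CC$, we may assume that $K=\CC$. By Lemma~\ref{lem:fixed}, the cone $Y$ contains a nonzero point with $p=2\lambda q$ and $\nabla U(q)=-2d\lambda^2q$ for some $\lambda$. Then $q\neq 0$, the point $[q]$ is a Darboux point, and $\lambda\neq 0$.

By Lemma~\ref{lem:generic}, we may assume that $[q]=[1:0:\dots:0]$ and $U=U_b$ with $b$ generic. The map $(q,p)\mapsto z$ of Construction~\ref{con:chart} sends our point to the origin. By~\eqref{eq:level}, its fibers on $E_\infty\cap\{q_0p_0W\neq0\}$ are finite unions of $\CC^*$-orbits. So the closure of the image of $Y$ is an irreducible $\xi_b$-invariant subvariety through the origin of dimension $\dim Y-1\geq 1$. By Proposition~\ref{prop:local}, we get $\dim Y=2r+1=\dim E_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
We argue as in~\cite{BL88}. Filter $A_n$ by giving weight $2$ to $q_j$ and weight $d$ to $\partial_{q_j}$, and let $p_j$ be the symbol of $\sqrt{-1}\,\partial_{q_j}$. The symbol of $\mathcal H$ is $H_U$. Let $J$ be a proper left ideal containing $\mathcal H$. Since $[\mathcal H,J]\subseteq J$, the ideal $\operatorname{gr}J$ is stable under $X_U$. By Bernstein's inequality, a nonzero finitely generated $A_n$-module has Gelfand--Kirillov dimension at least $n$ (see~\cite[Chapter 9]{Cou95}). So the zero set of $\operatorname{gr}J$ has dimension at least $n\geq 2$, and it equals $E_\infty$ by Theorem~\ref{thm:cones}. Hence $\operatorname{gr}J=(H_U)=\operatorname{gr}(A_n\mathcal H)$, which gives $J=A_n\mathcal H$.
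\end{proof}

\section{Invariant curves}\label{sec:curves}

In this section, we exclude invariant curves and prove Theorems~\ref{thm:dense} and~\ref{thm:leading}. We phrase the result in terms of poles, which is the form needed in Section~\ref{sec:indep}.

\begin{definition}
Let $F/K$ be an extension of differential fields that is finitely generated as a field extension. A discrete valuation $\nu$ of $F$, trivial on $K$, is \emph{tame} if there are $w_1,\dots,w_l\in\OO_\nu$, with $l=\trdeg_KF-1$, whose residues are algebraically independent over $K$ and such that $Dw_j\in\OO_\nu$ for all $j$.
\end{definition}

If $\trdeg_KF=1$, then every place of $F/K$ is tame.

\begin{theorem}\label{thm:minimal}
Let $V$ be generic, and let $F/K$ be as above. A solution $\gamma$ in $F$ has no pole at a tame valuation. Moreover, $\trdeg_KK(\gamma)$ is $0$ or $2n-1$.
\end{theorem}

\subsection{Formal trajectories}

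Suppose that $U=U_b$ with $b$ generic, and work at energy zero as in Construction~\ref{con:chart}. The eigenvalues of $\Lambda$ are irrational, so the equation $-u\,dz/du=\Xi(u,z)$ has a unique solution $\hat z=(\hat x,\hat y)\in u\,\CC[[u]]^{2r}$. Its coefficients are polynomials in the coefficients of $V-U$. Write $s=1/u$ and $\varphi=s\hat x$. By~\eqref{eq:slope}, the series $\varphi$ is the unique solution in $\CC[[1/s]]^r$ of
\begin{equation}\label{eq:trajectory}
2V\varphi_i''=(1+\varphi'\cdot\varphi')\,(\partial_iV-\varphi_i'\,\partial_0V)\qquad(1\leq i\leq r).
\end{equation}
Here $V$ and its derivatives are evaluated at $(s,\varphi(s))$, and in this section a prime denotes $d/ds$. We call $\varphi$ the \emph{formal trajectory} of $V$. It is \emph{algebraic} if all of its components are algebraic over $\CC(s)$. By Lemma~\ref{lem:generic}, a potential with generic leading form has a formal trajectory for each Darboux point and each energy.

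\begin{lemma}\label{lem:poles}
Suppose that $U$ is generic. Let $\gamma=(q,p)$ be a solution in $F$ of energy $h$ with a pole at a tame valuation $\nu$. Then, in the normalized coordinates of some Darboux point, we have $\nu(q_0)<0$ and $(q_1,\dots,q_r)=\varphi(q_0)$ in the completion of $F$, where $\varphi$ is the formal trajectory of $V-h$. Furthermore, $\varphi$ is algebraic.
\end{lemma}

\begin{proof}
Let $t\in F$ be a uniformizer. The completion is $k((t))$, where $k$ is the algebraic closure of $K(w_1,\dots,w_l)$ in it. Let $\delta_0$ be the derivation of $k$ that extends $D|_K$ and kills the $w_j$, and let $\delta_j=\partial/\partial w_j$. These act on $k((t))$ coefficientwise. With $\omega=Dt/t$, we have
\[
D=\delta_0+\sum_{j=1}^l(Dw_j)\,\delta_j+\omega\,t\partial_t
\]
on $K(w_1,\dots,w_l,t)$, and hence on $F$. This formula extends $D$ continuously to $k((t))$. By tameness, only the last summand can lower valuations. Define the valuation of a vector $f$ as the least valuation of its entries. If $\nu(\omega)\geq 0$, then $\nu(Df)\geq\nu(f)$. If $\nu(\omega)<0$ and $\nu(f)\neq 0$, then
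\begin{equation}\label{eq:leading}
Df\ \text{ and }\ \nu(f)\,\omega f\ \text{ have the same leading term.}
\end{equation}

Suppose that $\nu(q)\geq 0$. Then $p=Dq$ has a pole, so $\nu(\omega)<0$. By~\eqref{eq:leading}, the vector $Dp=-\nabla V(q)$ has a pole, which is absurd. Hence $\nu(q)<0$. By Lemma~\ref{lem:generic}(1), we have $\nu(D^2q)=(d-1)\nu(q)<\nu(q)$, so again $\nu(\omega)<0$. By~\eqref{eq:leading}, the leading coefficients of $q$, $p$, and $\nabla U(q)$ are proportional. They define a Darboux point, which is defined over $\CC$ because there are only finitely many. We normalize it. Then $u$ and $z$ have positive valuation at $\gamma$.

Both $z$ and $\hat z(u)$ satisfy $(q_0/p_0)Dz=\Xi(u,z)$. Suppose that $f=z-\hat z(u)$ is nonzero, with leading coefficient $\bar f\in k^{2r}$. Subtracting the two equations and applying~\eqref{eq:leading} to $f$ and to $q_0$, we get
\[
\frac{\nu(f)}{\nu(q_0)}\,\bar f=\Lambda\bar f.
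\]
This is impossible, as $\Lambda$ has no rational eigenvalue. So $z=\hat z(u)$.

By continuity, each of the derivations $\delta_1,\dots,\delta_l,\partial_t$ satisfies the chain rule for $\hat z(u)$. They form a basis of the $K$-derivations from $F$ to $k((t))$. Hence $dx_i\wedge du=0$ in $\Omega^2_{F/K}$, and $x_i$ is algebraic over $K(u)$. Since $\nu(u)>0$, the formal series $\hat x_i$ satisfies the same polynomial relation. Its coefficients lie in $\CC$, so it satisfies a relation over $\CC$ as well.
\end{proof}

\subsection{Transcendence of formal trajectories}

We now show that the formal trajectories of a generic potential are transcendental at every energy. We start with the linearized problem.

\begin{lemma}\label{lem:linear}
Let $\mu$ be transcendental, let $(\sigma,\tau)\in\CC^2\setminus\{0\}$, and let $g\neq 0$ be a polynomial of degree at most $d-3$. Then no algebraic function $w(s)$ satisfies
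\begin{equation}\label{eq:linear}
(s^d+\sigma)\,w''+\tfrac d2\,s^{d-1}w'-(\mu s^{d-2}+\tau)\,w=-g(s).
\end{equation}
\end{lemma}

\begin{proof}
Let $w$ be an algebraic solution. It is nonzero, and all of its branches are solutions. If a branch at infinity has leading exponent $\rho\in\QQ$, then the left side has leading exponent $\rho+d-2$, because $\rho(\rho-1)+d\rho/2\neq\mu$. So $\rho\leq -1$, and every branch vanishes at infinity.

Suppose that a branch has order $\rho<0$ at a point $s_0\in\CC$. If $s_0^d+\sigma\neq 0$, then the left side has order $\rho-2$. If $s_0^d+\sigma=0$ and $\sigma\neq 0$, then it has order $\rho-1$, because $\rho(\rho-\frac12)\neq 0$. If $s_0=\sigma=0$, then $\tau\neq0$ and it has order $\rho$. In each case the left side has a pole, which is impossible. So $w$ is holomorphic on its compact Riemann surface and has a zero. Hence $w=0$, a contradiction.
\end{proof}

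\begin{proposition}\label{prop:transcendental}
Let $V$ be generic. For every $h\in\CC$ and every Darboux point, the formal trajectory of $V-h$ is not algebraic.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the space of polynomials of degree at most $d-1$. By Lemma~\ref{lem:generic}(3), we may assume that $V=U_b+G_0$, where $b$ is generic and the coefficients of $G_0\in\mathcal A$ are algebraically independent over $\QQ(b)$. Fix $e\geq 1$. Let $\Sigma\subseteq\mathcal A$ be the set of $G$ such that each component $\varphi_i$ of the formal trajectory of $U_b+G$ satisfies a nonzero polynomial relation of degree at most $e$ in $(s,\varphi_i)$. This is a rank condition, so $\Sigma$ is closed and defined over $\QQ(b)$. It suffices to show that $\Sigma+\CC$ is not dense in $\mathcal A$.

We expand in the variables $q_1,\dots,q_r$:
\[
U_b+G=f(q_0)+\sum_ig_i(q_0)\,q_i+\tfrac12\sum_{i,j}M_{ij}(q_0)\,q_iq_j+\cdots.
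\]
Here $\deg g_i\leq d-2$. The coefficient of $q_0^{d-2}$ in $M$ is diagonal with entries $-\mu_i$, where $\mu_i=d/2-\alpha_i\beta_i$ is transcendental. So a unique translation of $q_1,\dots,q_r$ moves $G$ into the subspace $\mathcal A_0$ where $\deg g_i\leq d-3$ for all $i$. These translations preserve $\Sigma$ and commute with adding constants. Write $\mathcal A_0=\Gamma\times\mathcal A_1$, where $\Gamma\neq 0$ is the space of the vectors $g=(g_i)$ and $\mathcal A_1=\{g=0\}$. The subspace $\mathcal A_1$ contains the constants. Therefore, the proposition follows from the next claim.

\medskip
\noindent\textit{Claim.} Every irreducible component $Z$ of $\Sigma\cap\mathcal A_0$ that is not contained in $\mathcal A_1$ has codimension at least $2$ in $\mathcal A_0$.
\medskip

Suppose that $Z$ has codimension at most $1$. The scaling $G\mapsto\lambda^dG(q/\lambda)$ replaces $\varphi(s)$ by $\lambda\varphi(s/\lambda)$. So it preserves $Z$, and letting $\lambda\to 0$ shows that $0\in Z$. Blow up $\mathcal A_0$ along $\mathcal A_1$, with exceptional divisor $\PP(\Gamma)\times\mathcal A_1$. The strict transform $\widetilde Z$ maps onto $Z$, so it contains a point $([g],0)$. Consider the plane through this point given by
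\[
\Pi=\Big\{\Big([g],\,-\tfrac12\big(\sigma+\tau(q_1^2+\dots+q_r^2)\big)\Big)\ :\ (\sigma,\tau)\in\CC^2\Big\}.
\]
The blow-up is smooth and $\widetilde Z$ has codimension at most $1$. Hence $\widetilde Z\cap\Pi$ has positive dimension, and it contains a point $o$ with $(\sigma,\tau)\neq(0,0)$.

Let $\varepsilon$ be a linear form on $\Gamma$ with $\varepsilon(g)=1$. It is a local equation of the exceptional divisor at $o$. By uniqueness in~\eqref{eq:trajectory}, we have $\varphi=0$ on $\mathcal A_1$. So the coefficients of $w_i=\varphi_i/\varepsilon$ are regular near $o$. On a dense open subset of $\widetilde Z$, the series $w_i$ satisfies a nonzero relation of degree at most $e$. This condition is closed, so $w_i$ is algebraic at $o$.

Dividing~\eqref{eq:trajectory} by $\varepsilon$ and evaluating at $o$, we find
\[
2fw_i''=g_i+\sum_jM_{ij}w_j-f'w_i'.
\]
At $o$, we have $f=-\frac12(s^d+\sigma)$, and $M$ is diagonal with entries $-(\mu_is^{d-2}+\tau)$. So $w_i$ solves~\eqref{eq:linear} with right side $-g_i$. Choosing $i$ with $g_i\neq 0$ contradicts Lemma~\ref{lem:linear}. This proves the claim.
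\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
The first statement follows from Lemma~\ref{lem:poles} and Proposition~\ref{prop:transcendental}. For the second, we may assume that $K$ is algebraically closed. By Lemma~\ref{lem:infinity} and Theorem~\ref{thm:cones}, the transcendence degree is $0$, $1$, or $2n-1$. If it were $1$, then $\gamma$ would have a pole at some place of $K(\gamma)/K$, and this place is tame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $Z$ be an irreducible invariant subvariety. If $Z\subseteq E_h$, then its generic point is a solution in the differential field $(\CC(Z),X_V)$. By Theorem~\ref{thm:minimal}, the variety $Z$ is an equilibrium or $E_h$. Otherwise, $Z$ meets infinitely many energy levels, and the components of these intersections are invariant. There are finitely many equilibria by Lemma~\ref{lem:generic}(1). So $Z$ contains infinitely many energy levels, and $Z=\CC^{2n}$. For the last statement, note that the Zariski closure of an analytic solution is irreducible and invariant.
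\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:leading}]
By Lemma~\ref{lem:infinity} and Theorem~\ref{thm:cones}, a proper irreducible invariant subvariety of $E_h$ is a point or a curve. The generic point of such a curve has a pole at some place. By Lemma~\ref{lem:poles}, it satisfies $q=(q_0,\varphi(q_0))$ and $p=p_0\,(1,\varphi'(q_0))$ for the formal trajectory at some Darboux point. Equation~\eqref{eq:level} determines $p_0$ up to sign, so each Darboux point gives at most two curves. If $V$ is homogeneous, then $\varphi=0$.
\end{proof}

\section{Algebraic independence of solutions}\label{sec:indep}

In this section, we prove Theorem~\ref{thm:indep}. We need two lemmas, one on the topology of the energy levels and one on linear symmetries.

\begin{lemma}\label{lem:pi1}
If $U$ is generic, then every $E_h$ is normal and its smooth locus is simply connected.
\end{lemma}

\begin{proof}
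The singular points of $E_h$ are equilibria. So $E_h$ is a hypersurface of dimension at least $3$ with finitely many singular points, and it is normal. In the coordinates $p_\pm=p_0\pm\sqrt{-1}\,p_1$, its equation is $p_+p_-=f$, where $f$ is a nonconstant polynomial in the other $2n-2$ variables. The set $\{p_+\neq 0\}\simeq\CC^*\times\CC^{2n-2}$ is Zariski open in the smooth locus. So the fundamental group of the smooth locus is generated by a loop $|p_+|=1$ along which the other $2n-2$ variables are fixed. We fix them at a point where $f=0$ and $df\neq 0$. Then the loop bounds the disc $\{|p_+|\leq 1,\ p_-=0\}$, which lies in the smooth locus.
\end{proof}

\begin{lemma}\label{lem:scalar}
Let $U$ be generic, and let $A$ be a matrix over an algebraically closed field $K\supseteq\CC$ with $\nabla U(Aq)=A\,\nabla U(q)$ for all $q$. Then $A$ is a scalar.
\end{lemma}

\begin{proof}
The map $(q,p)\mapsto(Aq,Ap)$ preserves $X_U$, so $X_U$ kills $H_U(Aq,Ap)$. The components of the zero set of this polynomial on $E_\infty$ are invariant cones of dimension at least $2n-2\geq 2$. By Theorem~\ref{thm:cones}, we get $H_U(Aq,Ap)=\lambda H_U(q,p)$ for some $\lambda\in K$. That is, $A^TA=\lambda\,\mathrm{Id}$ and $U\circ A=\lambda U$. If $\lambda\neq 0$, we conclude by Lemma~\ref{lem:generic}(2). If $\lambda=0$ and $A\neq 0$, then the image of $A$ is isotropic, and $\nabla U$ induces an endomorphism of its projectivization. A fixed point of this endomorphism is an isotropic Darboux point, contrary to Lemma~\ref{lem:generic}(1).
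\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
We may assume that $K$ and $L$ are algebraically closed. Suppose that the statement fails, and choose a maximal subfamily for which it holds. After renumbering, we have $\trdeg_KK(\gamma_1,\dots,\gamma_m)=m(2n-1)$, and there is a further solution $\gamma_0$ in the family. By Theorem~\ref{thm:minimal}, it is algebraic over $K(\gamma_1,\dots,\gamma_m)$. We write $\gamma_j=(q^{(j)},p^{(j)})$ and denote its energy by $h_j$. The differential ring $K[\gamma_1,\dots,\gamma_m]$ is the coordinate ring of the normal variety $P=E_{h_1}\times\dots\times E_{h_m}$ over $K$.

\medskip
\noindent\textit{Step 1: The coordinates of $\gamma_0$ lie in $\OO(P)$.}
The generic point of an irreducible $D$-invariant subvariety of $P$ is a tuple of solutions. Applying Theorem~\ref{thm:minimal} to them one at a time, we see that its dimension is a multiple of $2n-1$. In particular, $P$ has no invariant prime divisor.

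Let $P'\to P$ be the normalization in $K(\gamma_0,\dots,\gamma_m)$. Each prime divisor of $P'$ is finite over a prime divisor of $P$. So its valuation is tame, as we can take the $w_j$ in $\OO(P)$. By Theorem~\ref{thm:minimal}, the coordinates of $\gamma_0$ lie in $\OO(P')$. Thus $\OO(P')$ is the normalization of $K[\gamma_0,\dots,\gamma_m]$, and it is stable under $D$.

Suppose that a prime divisor of $P'$ is ramified over a prime divisor of $P$ with local equation $f$. Then $f$ vanishes to order at least $2$ along the former, so $Df$ vanishes on both. The divisor of $P$ would be invariant, which is impossible. By purity of the branch locus, $P'\to P$ is \'etale over the smooth locus of $P$. This locus has no nontrivial connected \'etale cover, by Lemma~\ref{lem:pi1} and the invariance of the fundamental group under extension of algebraically closed fields of characteristic zero~\cite{SGA1}. Hence $P'=P$.

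\medskip
\noindent\textit{Step 2: The position $q^{(0)}$ is an affine function of $q^{(1)},\dots,q^{(m)}$.}
The weights define a filtration of $\OO(P)$ whose associated graded ring is the domain $\OO(E_\infty^m)$. The derivation $D$ raises weights by at most $d-2$. Let $e$ be the largest weight of an entry of $q^{(0)}$. We have $e>0$, since $\gamma_0$ is not defined over $K$. By Lemma~\ref{lem:generic}(1), the largest weight of an entry of $\nabla V(q^{(0)})=-D^2q^{(0)}$ is $(d-1)e$. Therefore
\[
(d-1)e\leq e+2(d-2),
\]
so $e\leq 2$. The momenta have weight $d\geq 3$. Hence $q^{(0)}=c+\sum_{j\geq1}A_jq^{(j)}$ for a vector $c$ and matrices $A_j$ over $K$, where the $A_j$ are not all zero.

\medskip
\noindent\textit{Step 3: The solution $\gamma_0$ is one of the $\gamma_j$.}
We substitute this expression in Newton's equation. The momenta appear only in the term $2\sum_j(DA_j)p^{(j)}$. Together with $1$, they are linearly independent over the polynomial ring $K[q^{(1)},\dots,q^{(m)}]$. So $DA_j=0$, and we obtain the polynomial identity
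\begin{equation}\label{eq:affine}
\nabla V\Big(c+\sum_jA_jq^{(j)}\Big)+D^2c=\sum_jA_j\nabla V(q^{(j)}).
\end{equation}
Its part of degree $d-1$ is $\nabla U(\sum_jA_jq^{(j)})=\sum_jA_j\nabla U(q^{(j)})$. Setting all but one of the $q^{(j)}$ equal to zero, we see from Lemma~\ref{lem:scalar} that each $A_j$ is a scalar. If two of them were nonzero, then $\nabla U$ would be additive, which is false as $d\geq 3$. So we may assume that $q^{(0)}=c+\zeta q^{(1)}$, where $\zeta^{d-2}=1$.

Let $V_{d-1}$ be the part of degree $d-1$ of $V$, and let $\partial_c$ be the derivative in the direction $c$. The part of degree $d-2$ of~\eqref{eq:affine} is $\nabla\partial_cU+\nabla V_{d-1}=\zeta\,\nabla V_{d-1}$. Thus
\[
\partial_cU=(\zeta-1)\,V_{d-1}.
\]
The space of forms of degree $d-1$ has dimension greater than $n$, so the generic form $V_{d-1}$ is not in the span of the partial derivatives of $U$. Hence $\zeta=1$ and $\partial_cU=0$. Taking the gradient and evaluating at $c$ gives $\nabla U(c)=0$, so $c=0$. Therefore $\gamma_0=\gamma_1$, contradicting that the solutions are distinct.
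\end{proof}

\section{Examples and questions}\label{sec:examples}

We close with examples that illustrate the hypotheses and with two open problems.

\begin{example}
By the Lindemann--Weierstrass theorem, the numbers $e^{\sqrt{\ell}}$, with $\ell$ prime, are algebraically independent. So nonzero rational multiples of them give explicit generic potentials, arbitrarily close to any real polynomial of degree $d$. If $d$ is even and the leading form is positive definite, then the real energy levels are compact. Every periodic orbit and every invariant torus of such a system is Zariski dense in an energy level.
\end{example}

\begin{example}
The bounds on $n$ and $d$ in Theorem~\ref{thm:indep} cannot be dropped. A generic quadratic potential separates after an orthogonal change of coordinates, so it has $n$ independent polynomial first integrals. If $n=1$ and $d\in\{3,4\}$, then the solutions at a general energy are elliptic functions, and any two time translates of a solution are algebraically dependent.
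\end{example}

\begin{example}
The terms of lower degree matter in Theorems~\ref{thm:dense} and~\ref{thm:indep}. Let $V$ be a generic form. The motion along a Darboux direction gives invariant curves in every energy level, so the curves of Theorem~\ref{thm:leading} do occur. Moreover, if $\zeta^{d-2}=1$, then $\zeta\gamma$ is a solution whenever $\gamma$ is.
\end{example}

\subsection{Questions}

Our proof removes a proper closed set of potentials for each bound on the degree of an invariant subvariety. The union of these sets could contain all potentials with algebraic coefficients.

\begin{question}
For given $n\geq 2$ and $d\geq 3$, do the conclusions of Theorems~\ref{thm:dense} and~\ref{thm:indep} hold for some potential with rational coefficients?
\end{question}

Lemma~\ref{lem:fixed} uses that the vector field has no poles. So the argument does not apply to gravitational potentials, for which Saari's conjecture is a statement about one particular invariant set (see~\cite{SS07}).

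\begin{question}
What are the invariant subvarieties of the Newtonian $N$-body problem with generic masses?
\end{question}

\begin{thebibliography}{Ume90}

\bibitem[BL88]{BL88}
J.~Bernstein and V.~Lunts, \emph{On non-holonomic irreducible $D$-modules}, Invent. Math. \textbf{94} (1988).

\bibitem[Bot67]{Bot67}
R.~Bott, \emph{Vector fields and characteristic numbers}, Michigan Math. J. \textbf{14} (1967).

\bibitem[Cou95]{Cou95}
S.~C. Coutinho, \emph{A primer of algebraic $D$-modules}, Cambridge University Press, 1995.

\bibitem[CP06]{CP06}
S.~C. Coutinho and J.~V. Pereira, \emph{On the density of algebraic foliations without algebraic invariant sets}, J. Reine Angew. Math. \textbf{594} (2006).

\bibitem[DF23]{DF23}
M.~DeVilbiss and J.~Freitag, \emph{Generic differential equations are strongly minimal}, Compos. Math. \textbf{159} (2023), arXiv:2106.02627.

\bibitem[Fer23]{Fer23}
E.~Fermi, \emph{Beweis, dass ein mechanisches Normalsystem im allgemeinen quasi-ergodisch ist}, Phys. Z. \textbf{24} (1923).

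\bibitem[IY08]{IY08}
Yu.~Ilyashenko and S.~Yakovenko, \emph{Lectures on analytic differential equations}, Grad. Stud. Math. 86, Amer. Math. Soc., 2008.

\bibitem[Jao23]{Jao23}
R.~Jaoui, \emph{On the density of strongly minimal algebraic vector fields}, arXiv:2301.06362.

\bibitem[Jou79]{Jou79}
J.-P. Jouanolou, \emph{\'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.

\bibitem[Lun89]{Lun89}
V.~Lunts, \emph{Algebraic varieties preserved by generic flows}, Duke Math. J. \textbf{58} (1989).

\bibitem[MM74]{MM74}
L.~Markus and K.~R. Meyer, \emph{Generic Hamiltonian dynamical systems are neither integrable nor ergodic}, Mem. Amer. Math. Soc. \textbf{144} (1974).

\bibitem[MP04]{MP04}
A.~J. Maciejewski and M.~Przybylska, \emph{Darboux polynomials and first integrals of natural polynomial Hamiltonian systems}, Phys. Lett. A \textbf{326} (2004), arXiv:math/0404366.

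\bibitem[MR01]{MR01}
J.~J. Morales-Ruiz and J.-P. Ramis, \emph{A note on the non-integrability of some Hamiltonian systems with a homogeneous potential}, Methods Appl. Anal. \textbf{8} (2001).

\bibitem[Nis88]{Nis88}
K.~Nishioka, \emph{A note on the transcendency of Painlev\'e's first transcendent}, Nagoya Math. J. \textbf{109} (1988).

\bibitem[Nis04]{Nis04}
K.~Nishioka, \emph{Algebraic independence of Painlev\'e first transcendents}, Funkcial. Ekvac. \textbf{47} (2004).

\bibitem[NP14]{NP14}
J.~Nagloo and A.~Pillay, \emph{On the algebraic independence of generic Painlev\'e transcendents}, Compos. Math. \textbf{150} (2014).

\bibitem[Poi92]{Poi92}
H.~Poincar\'e, \emph{Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}, vol.~I, Gauthier-Villars, 1892.

\bibitem[Prz07]{Prz07}
M.~Przybylska, \emph{Finiteness of integrable $n$-dimensional homogeneous polynomial potentials}, Phys. Lett. A \textbf{369} (2007), arXiv:nlin/0701059.

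\bibitem[Sei66]{Sei66}
A.~Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. \textbf{16} (1966).

\bibitem[Sei67]{Sei67}
A.~Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. \textbf{89} (1967).

\bibitem[SGA1]{SGA1}
A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971, Expos\'es X, XII, and XIII.

\bibitem[SS07]{SS07}
T.~Schmah and C.~Stoica, \emph{Saari's conjecture is true for generic vector fields}, Trans. Amer. Math. Soc. \textbf{359} (2007), arXiv:math/0510012.

\bibitem[Sta85]{Sta85}
J.~T. Stafford, \emph{Non-holonomic modules over Weyl algebras and enveloping algebras}, Invent. Math. \textbf{79} (1985).

\bibitem[Ume90]{Ume90}
H.~Umemura, \emph{Second proof of the irreducibility of the first differential equation of Painlev\'e}, Nagoya Math. J. \textbf{117} (1990).

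\bibitem[Yos87]{Yos87}
H.~Yoshida, \emph{A criterion for the non-existence of an additional integral in Hamiltonian systems with a homogeneous potential}, Phys. D \textbf{29} (1987).

\end{thebibliography}

\end{document}
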